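\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Dahlberg's theorem and fully nonlinear equations in Lipschitz domains}
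\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Dahlberg's theorem, a positive harmonic function vanishing on a Lipschitz boundary has a finite, nonzero normal derivative almost everywhere. We show that this property characterizes the linear equations among all positively homogeneous, uniformly elliptic equations $F(D^2u)=0$. For every other such equation it fails at almost every boundary point of a generic $C^1$ domain (Theorem \ref{main1}). No convexity or smoothness of $F$ is assumed. We also identify what replaces it for Pucci's operators: up to a null set, a finite nonzero normal derivative forces a Dini condition on the Jones numbers of the boundary. The converse holds in the plane, and in every dimension if the ellipticity ratio is close to one (Theorem \ref{main2}).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the normal derivative, at almost every boundary point, of positive viscosity solutions of
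\begin{equation}\label{main}
\begin{cases}
F(D^2u)=0 & \text{in } \Omega\cap B,\\
u=0 & \text{on } \pa\Omega\cap B,
\end{cases}
\end{equation}
where $\Omega\subset\RR^n$, $n\ge2$, is a Lipschitz domain, $B$ is a ball, and $F$ is uniformly elliptic and positively homogeneous.

At a given boundary point, a $C^{1,\mathrm{Dini}}$ condition gives both the Hopf lemma and a Lipschitz bound. For non-divergence and fully nonlinear equations this is shown in \cite{Saf,MW,LZ}. Without such a condition these conclusions can fail at individual points, already for the Laplacian (see \cite{AN}). A Lipschitz or $C^1$ boundary need not satisfy a Dini condition on any set of positive measure. Even so, Dahlberg proved in 1977 that for harmonic functions the bad points are negligible.

\begin{theorem}[\cite{Dah}, see also \cite{JK}]\label{dahlberg}
Let $u>0$ be harmonic in $\Omega\cap B$ and vanish continuously on $\pa\Omega\cap B$. Then $\nabla u$ has a finite, nonzero nontangential limit, normal to $\pa\Omega$, at almost every point of $\pa\Omega\cap B$.
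\end{theorem}

Linearity is not needed for such a statement. Three decades later Lewis and Nystr\"om obtained the following.

\begin{theorem}[\cite{LN1,LN2}]\label{ln}
The conclusion of Theorem \ref{dahlberg} holds for positive $p$-harmonic functions, $1<p<\infty$.
\end{theorem}

It is natural to ask whether Theorem \ref{dahlberg} also extends to \eqref{main}. These equations have the same translation and scaling invariances as the $p$-Laplacian, and they satisfy the boundary Harnack principle. As far as we know, the question has remained open even for Pucci's operators in the plane.

We answer it for the whole class. Theorem \ref{main1} states that Dahlberg's theorem holds for \eqref{main} if and only if the equation is linear. Otherwise it fails almost everywhere in a generic $C^1$ domain. In particular, every concave nonlinear equation has a positive solution in a $C^1$ domain whose Dirichlet and Neumann data both vanish almost everywhere. For the Laplacian this is impossible even without a sign condition, by a theorem of Tolsa \cite{Tol}.

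Theorem \ref{main2} locates the good points on an arbitrary Lipschitz graph. Let $\beta(x',r)$ measure how far the graph is from a hyperplane at the point $x'$ and scale $r$. Dorronsoro's theorem \cite{Dor} gives $\int_0^1\beta^2\,dr/r<\infty$ almost everywhere. For Pucci's operators the relevant quantity turns out to be $\int_0^1\beta\,dr/r$, however close the ellipticity ratio is to one.

The mechanism is as follows. A small, rapid oscillation of the boundary multiplies the normal derivative by an oscillating factor, which we compute by a compactness argument in the spirit of Caffarelli \cite{Caf}. To first order, the logarithm of this factor has the same mean as the flux of a periodic solution in a half-space. The main step is Lemma \ref{rigidity}: if all these fluxes vanish, then the equation is linear. To prove it we show that the zero set of $F$, viewed as a graph, has a mean value property of its own. Once one flux is nonzero, its effect accumulates linearly over many scales, while the slope of the boundary only performs a random walk.

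Finally, we describe the closest earlier constructions. Wolff amplified the failure of a mean value property along lacunary scales to disprove Fatou's theorem for the $p$-Laplacian \cite{W1}. In \cite{W2} he perturbed a boundary scale by scale while following the mean of $\log|\nabla u|$. Lemma \ref{density} uses both ideas. The singular elliptic measures of \cite{MMS} come from rough $x$-dependent coefficients and occur in smooth domains, where the Hopf lemma holds everywhere. The Fatou theorems of \cite{FGMS} concern the boundary values of $u$ rather than its gradient.

Section \ref{prelim} fixes notation and collects the estimates we need. The results are stated in Section \ref{results}. Section \ref{lemmas} contains the rigidity lemma and the compactness and perturbation lemmas, and Section \ref{proofs} contains the proofs of the theorems.

\section{Preliminaries}\label{prelim}

\subsection{Geometric structure}
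We write $x=(x',x_n)$, denote balls of $\RR^{n-1}$ by $B'_r(x')$, and set $\TT=\RR^{n-1}/\ZZ^{n-1}$. Given $\phi:\RR^{n-1}\to\RR$ with Lipschitz constant $L$, put
\[
d(x)=x_n-\phi(x'),\qquad \Omega_\phi=\{d>0\},\qquad D_r(x_0')=\{|x'-x_0'|<r,\ 0<d<r\}.
\]
We abbreviate $u(x';t)=u(x',\phi(x')+t)$.

\begin{definition}
The Jones numbers of $\phi$ and the \emph{Dini set} of $\phi$ are
\[
\beta(x',r)=\inf_{\ell\text{ affine}}r^{-n}\int_{B'_r(x')}|\phi-\ell|\,dy',\qquad
\cB(\phi)=\Big\{x':\int_0^1\beta(x',r)\,\frac{dr}{r}<\infty\Big\}.
\]
\end{definition}

\subsection{Fully nonlinear equations}
For $0<\lambda\le\Lambda$, Pucci's operators are $\pp^+(M)=\Lambda\tr M^+-\lambda\tr M^-$ and $\pp^-(M)=-\pp^+(-M)$. Throughout, $F$ is a function on symmetric matrices with
\begin{gather}
\pp^-(M-N)\le F(M)-F(N)\le\pp^+(M-N),\label{ell}\\
F(tM)=tF(M)\qquad\text{for } t\ge0.\label{hom}
\end{gather}

\begin{definition}
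Let $\Sigma=\{M:F(M)=0\}$. The equation $F(D^2u)=0$ is \emph{linear} if $\Sigma$ is a hyperplane.
\end{definition}

In the linear case the solutions become harmonic after a linear change of variables. Let $\cS$ be the class of continuous functions with $\pp^-(D^2w)\le0\le\pp^+(D^2w)$ in the viscosity sense. The following facts need only \eqref{ell} and $F(0)=0$, and their constants depend on $F$ only through $\lambda,\Lambda$. See \cite{CC} for (F1) and (F2), and \cite{SS} for (F3) and (F4).

\begin{enumerate}[(F1)]
\item The difference of two solutions lies in $\cS$. Nonnegative functions in $\cS$ satisfy Harnack's inequality. If $\pp^+(D^2w)\ge0$ in $B_r$, then for every $q>0$ we have the local maximum principle
\[
\sup_{B_{r/2}}w\le C_q\Big(\fint_{B_r}(w^+)^q\Big)^{1/q}.
\]
Solutions satisfy interior $C^{1,\alpha}$ estimates, and are $C^{2,\alpha}$ if $F$ is convex or concave.

\item The Dirichlet problem with continuous data is uniquely solvable in Lipschitz domains by Perron's method. If $w\in\cS(D_r)$ and $w\le0$ on the graph, then $w\le C(d/r)^\alpha\sup w^+$ in $D_{r/2}$. Letting $r\to\infty$ gives the maximum principle for bounded functions of $\cS(\Omega_\phi)$. The Hopf lemma holds on $C^2$ boundaries.

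\item On a $C^2$ portion of the boundary with $C^{1,\alpha}$ data, solutions are $C^{1,\alpha'}$ up to the boundary for some $\alpha'>0$, with the corresponding estimate.

\item If $w$ is a solution in the unit half ball with $C^3$ data $g$ on $\{x_n=0\}$, then at each boundary point $z$ with $|z|\le1/2$ there is a quadratic polynomial $P_z$ such that $F(D^2P_z)=0$ and
\[
|D^2P_z|\le CW,\qquad |w(x)-P_z(x)|\le CW|x-z|^{2+\alpha},\qquad W=\|w\|_\infty+\|g\|_{C^3}.
\]
\end{enumerate}

\subsection{Boundary Harnack Lemma}
The next lemma and its corollary are due to De Silva and Savin \cite{DS} for linear equations. We include their argument, since we need it for the class $\cS$. Constants depend on $n,\lambda,\Lambda,L$.

\begin{lemma}\label{dss}
There are $\sigma\in(0,1/4)$ and $M_0>1$ with the following property. Suppose $w\in\cS(D_r(x_0'))$ vanishes continuously on the graph, $w\ge-1$, and $w\ge M_0$ where $d\ge\sigma r$. Then $w(x_0';t)>0$ for $0<t<r$.
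\end{lemma}

\begin{proof}
Apply Harnack's inequality to $w+1$ along vertical segments. This gives $c\in(0,1/2)$, independent of $\sigma$, such that $w\ge2c(M_0+1)-1$ in $D_{r/2}\cap\{d\ge\sigma r/2\}$. With $M_0=1/c$, the right side exceeds $cM_0$.

Extended by zero below the graph, $w^-$ is a subsolution. It is bounded by $1$ and supported in a set of measure at most $C\sigma r^n$. By (F1), $w^-\le C\sigma\le c$ in $D_{r/2}$ if $\sigma$ is small. So $w/c$ satisfies the hypotheses in $D_{r/2}$, and we iterate.
\end{proof}

\begin{corollary}\label{bhp}
Let $u,v$ be positive solutions of $F=0$ in $D_{4r}(x_0')$ which vanish continuously on the graph, with $u(x_0';r)=v(x_0';r)=1$. Then $C^{-1}v\le u\le Cv$ in $D_r(x_0')$.
\end{corollary}

\begin{proof}
Harnack chains give $v\le C(d/r)^{-C}$ in $D_{3r}$, so a small power of $v$ is integrable. The local maximum principle for the zero extension yields $v\le C_1$ in $D_{2r}$. Also $u\ge c$ in $D_{2r}\cap\{d\ge\sigma r\}$. By \eqref{hom}, $(Ku-v)/C_1\in\cS$. For large $K$, Lemma \ref{dss} applies to this function in $D_r(x')$ for every $x'\in B'_r(x_0')$. Hence $v\le Ku$, and we exchange the roles of $u$ and $v$.
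\end{proof}

\section{Main Theorems}\label{results}

By a \emph{positive solution near $x'$} we mean a positive solution of $F(D^2u)=0$ in some $D_r(x')$ which vanishes continuously on the graph.

\begin{definition}\label{nondeg}
We write $x'\in\cN(F,\phi)$ if a positive solution $u$ near $x'$ satisfies
\[
0<\liminf_{t\downarrow0}\frac{u(x';t)}{t}\le\limsup_{t\downarrow0}\frac{u(x';t)}{t}<\infty.
\]
By Corollary \ref{bhp}, this does not depend on the choice of $u$.
\end{definition}

\begin{theorem}\label{main1}
Let $F$ satisfy \eqref{ell} and \eqref{hom}.
\begin{enumerate}[(i)]
\item If the equation is linear, then $\cN(F,\phi)$ has full measure for every Lipschitz $\phi$.
\item If it is not linear, then $\cN(F,\phi)$ has measure zero for all $\phi$ in a dense $G_\delta$ subset of $C^1(\TT)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
Let $F$ satisfy \eqref{ell} and \eqref{hom}, and let $\phi$ be Lipschitz.
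\begin{enumerate}[(i)]
\item If $F$ is convex or concave and $\Sigma$ contains no line through the origin, then almost every point of $\cN(F,\phi)$ lies in $\cB(\phi)$.
\item If $n=2$, or if $\Lambda/\lambda\le1+c_n$ for a dimensional constant $c_n>0$, then almost every point of $\cB(\phi)$ lies in $\cN(F,\phi)$.
\end{enumerate}
\end{theorem}

Part (i) applies to $\pp^\pm$ whenever $\lambda<\Lambda$. For these operators the two sets therefore agree up to a null set under the hypothesis of (ii). For convex or concave $F$ we can also say what happens off $\cN(F,\phi)$.

\begin{corollary}\label{limits}
Let $F$ be convex or concave and $\phi$ Lipschitz. For almost every $x'$ and every positive solution $u$ near $x'$, the limit of $u(x';t)/t$ as $t\downarrow0$ exists in $[0,\infty]$. At almost every $x'\notin\cN(F,\phi)$ it equals $\infty$ if $F$ is convex. If $F$ is concave it equals $0$ there, and $\nabla u\to0$ nontangentially.
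\end{corollary}

\begin{remark}
We make no claim about Theorem \ref{main2}(ii) when $n\ge3$ and $\Lambda/\lambda$ is large. Its proof needs a barrier decaying faster than $|x|^{2-n}$ (Lemma \ref{barrier}).
\end{remark}

\section{Some useful Lemmas}\label{lemmas}

\subsection{Rigidity Lemma}
For $Q\in\Sigma$ and $g\in C(\TT)$, let $w[Q,g]$ be the bounded solution of
\[
F(Q+D^2w)=0\quad\text{in }\{x_n>0\},\qquad w(\cdot,0)=g.
\]
Constants solve this equation. So by (F2), $w[Q,g]$ exists, is unique and periodic, is monotone in $g$, and depends continuously on $(Q,g)$, locally uniformly.

\begin{lemma}\label{rigidity}
If $\int_\TT\pa_nw[0,g](x',0)\,dx'=0$ for every $g\in C^\infty(\TT)$, then the equation is linear.
\end{lemma}

\begin{proof}
Let $\cG$ be the set of $Q\in\Sigma$ such that
\begin{equation}\label{mean}
\int_\TT w[Q,g](x',t)\,dx'=\int_\TT g\,dx'\qquad\text{for all } t>0,\ g\in C(\TT).
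\end{equation}
This set is closed. By (F3) and mollification, the hypothesis extends to $g\in C^{1,\alpha}$. Applying it to the data $w[0,g](\cdot,t)$ shows that the left side of \eqref{mean} has zero derivative in $t$ when $Q=0$. Thus $0\in\cG$.

For $Q\in\cG$ and smooth $g$, write $w=w[Q,g]$ and $J(z)=D^2P_z$, with $P_z$ given by (F4) for the operator $F(Q+\cdot)$. Then $Q+J(z)\in\Sigma$. Comparing $P_z$ at nearby points shows that $J$ is continuous and that $J_{ij}=\pa_i\big(\pa_jw(\cdot,0)\big)$ for $i<n$. These entries have mean zero. So does $J_{nn}$, as we see by inserting the expansion (F4) in \eqref{mean} and letting $t\to0$. Hence
\begin{equation}\label{zeromean}
\int_\TT J(z)\,dz=0.
\end{equation}

\smallskip\noindent\textbf{Step 1: $Q'=Q+J(z)$ belongs to $\cG$.}
We may take $z=0$. Fix $h\in C(\TT)$ with $h\ge0$. Let $0\le\chi\le1$ be continuous, equal to $1$ on $[-R,R]^{n-1}$ and supported in $[-R-1,R+1]^{n-1}$. For small $r$, let $g_r$ be the periodic function equal to $g+r^2(\chi h)(x'/r)$ on $[-\frac12,\frac12]^{n-1}$, and set
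\[
v_r(x)=r^{-2}\big(w[Q,g_r]-w\big)(rx).
\]
Then $0\le v_r\le\|h\|_\infty$. Since $Q\in\cG$, the integral of $v_r(\cdot,t)$ over one period equals $\int\chi h$.

By (F4), $v_r$ differs from $r^{-2}(w[Q,g_r]-P_0)(rx)$ by a term tending to zero locally uniformly, and the latter function solves $F(Q'+D^2\,\cdot)=0$. So a subsequence of $v_r$ converges locally uniformly to a bounded solution $v\ge0$ of that equation with data $\chi h$. By Fatou's lemma,
\[
\int_{\RR^{n-1}}v(x',t)\,dx'\le\int\chi h.
\]
The function $v-w[Q',h]\in\cS$ is bounded by $\|h\|_\infty$ and vanishes on $[-R,R]^{n-1}\times\{0\}$. By (F2), its value at $(x',t)$ is $O((t/\rho)^\alpha)$ if $x'$ lies in this cube at distance $\rho$ from its boundary. Dividing by $(2R)^{n-1}$ and letting $R\to\infty$, we get $\int_\TT w[Q',h](\cdot,t)\le\int_\TT h$.

For $h\le0$ the same argument gives the opposite inequality. Adding a constant to $h$ adds the same constant to $w[Q',h]$, so both inequalities hold for all $h$. Thus $Q'\in\cG$.

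\smallskip\noindent\textbf{Step 2: a family of measures.}
Let $V$ be the space of symmetric matrices with vanishing $nn$ entry, and let $\pi$ be the orthogonal projection onto $V$. By \eqref{ell} and \eqref{hom},
\[
\Sigma=\{X+H(X)\,e_n\otimes e_n:X\in V\},
\]
where $H$ is Lipschitz and positively homogeneous. For $\tau\in\ZZ^{n-1}\setminus\{0\}$, let $\Pi_\tau\subset V$ be the plane spanned by $\tau\otimes\tau$ and $\tau\otimes e_n+e_n\otimes\tau$. Until the end of the proof, constants may depend on $\tau$.

Let $Q\in\cG$, $X=\pi Q$, $\ve>0$ and $g=\ve\cos(2\pi\,\tau\cdot x')$. By uniqueness, $w$ depends only on $\tau\cdot x'$ and $x_n$, so $\pi J\in\Pi_\tau$. Let $\mu_{X,\ve}$ be the image of Lebesgue measure on $\TT$ under $\pi J/\ve$. By (F4) and \eqref{zeromean}, this probability measure is supported in $\{|Z|\le C\}$, has barycentre zero, and satisfies
\begin{equation}\label{mvp}
H(X)=\int H(X+\ve Z)\,d\mu_{X,\ve}(Z).
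\end{equation}
We claim that for every linear form $\ell$ on $\Pi_\tau$,
\begin{equation}\label{nd}
\int|\ell|\,d\mu_{X,\ve}\ge c|\ell|,
\end{equation}
with $c>0$ independent of $X$ and $\ve$.

Write $\ell(Z)=a\,Z\tau\cdot\tau+b\,Z\tau\cdot e_n$, $v=w/\ve$, and $\psi=(a\pa_\tau v+b\pa_nv)(\cdot,0)$. Then $\ell(\pi J/\ve)=\pa_\tau\psi$, so $\osc\psi\le C\int|\ell|\,d\mu_{X,\ve}$. We have $v\in\cS$, $|v|\le1$, and $|\nabla v|\le C$ by (F3). In particular $1-v\ge1$ at some point of fixed positive height. At a maximum point of $g$, Harnack's inequality and the Hopf lemma therefore give $\pa_nv\le-c$. At a minimum point, $\pa_nv\ge0$. At both points $\pa_\tau v=0$. Hence $|b|\le C\osc\psi$. Since $\pa_\tau v(\cdot,0)$ has oscillation $4\pi|\tau|^2$, also $|a|\le C\osc\psi$. This proves \eqref{nd}.

\smallskip\noindent\textbf{Step 3: $\cG=\Sigma$.}
Suppose a translate of $\Pi_\tau$ meets $\pi\cG$ and contains a point $Y\notin\pi\cG$. Let $X$ be a point of $\pi\cG$ in this translate nearest to $Y$. By Step 1, $|X+\ve Z-Y|\ge|X-Y|$ on the support of $\mu_{X,\ve}$. So the form $\ell(Z)=\langle X-Y,Z\rangle$ is at least $-C\ve$ there. It has mean zero, hence $\int|\ell|\,d\mu_{X,\ve}\le C\ve$. This contradicts \eqref{nd} for small $\ve$.

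Thus $\pi\cG$ is invariant under translation by each $\Pi_\tau$. These planes span $V$, and $0\in\pi\cG$. So $\pi\cG=V$, and \eqref{mvp} holds for every $X\in V$.

\smallskip\noindent\textbf{Step 4: $H$ is linear.}
The covariance matrices of the $\mu_{X,\ve}$ lie between $cI$ and $CI$, by \eqref{nd}. Insert in \eqref{mvp} a test function touching $H$ at $X$, and let $\ve\to0$. This shows that on each plane $X+\Pi_\tau$ the function $H$ belongs to the two-dimensional class $\cS$, with constants $c,C$.

Consider first $\Pi_\tau$ itself, where $H$ is homogeneous. On a closed sector of opening less than $180^\circ$, let $\ell$ be the linear function agreeing with $H$ on both sides. Let $m$ be a linear function that is positive on the sector away from $0$. If $\kappa=\max(H-\ell)/m$ were positive, then $\kappa m-(H-\ell)\ge0$ would vanish at an interior point. By Harnack's inequality it would vanish identically, which is false on the sides. So $H\le\ell$, and similarly $H\ge\ell$. Hence $H$ is linear on $\Pi_\tau$.

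For any $X\in V$, the function $Z\mapsto H(X+Z)-H(Z)$ is now in $\cS(\Pi_\tau)$. It is bounded because $H$ is Lipschitz, so it is constant by Harnack's inequality. Thus $H(X+Z)=H(X)+H(Z)$ for all $X\in V$ and $Z\in\Pi_\tau$. Since the planes $\Pi_\tau$ span $V$, $H$ is linear.
\end{proof}

\subsection{Compactness Lemmas}
For $p\in\RR^{n-1}$ and $g\in C^1(\TT)$, let $U_{p,g}$ be the solution of $F=0$ in $\{y_n>p\cdot y'+g(y')\}$ which vanishes on the boundary and differs from $y_n-p\cdot y'$ by a bounded function. By (F2) it exists, is unique and positive, and
\[
|U_{p,g}-(y_n-p\cdot y')|\le\|g\|_\infty.
\]
If $g\in C^2$, let $\Theta(p,g)(y')$ be the value of $\pa_nU_{p,g}$ at the boundary point over $y'$. It is periodic, and positive by the Hopf lemma. We put
\[
u_\phi=U_{0,\phi},\qquad s_\phi=\Theta(0,\phi).
\]
Extending $u_\phi$ by zero, we get from the maximum principle
\begin{equation}\label{sandwich}
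u_\phi(x-\delta e_n)\le u_\psi(x)\le u_\phi(x+\delta e_n)\qquad\text{if }\|\phi-\psi\|_\infty\le\delta.
\end{equation}

Next let $w$ be the bounded solution of $F=0$ in $\{y_n>p\cdot y'\}$ with data $-g(y')$, and define
\[
N(p,g)(y')=\pa_nw(y',p\cdot y'),\qquad \cD(p,g)=\int_\TT N(p,g)\,dy'.
\]
By (F3) and uniqueness, $\Theta$ and $N$ are continuous maps from $\RR^{n-1}\times C^2(\TT)$ to $C(\TT)$. By \eqref{hom}, $N(p,tg)=tN(p,g)$ for $t\ge0$.

The shear $y_n\mapsto y_n-p\cdot y'$ preserves \eqref{hom}, uniform ellipticity and nonlinearity. So Lemma \ref{rigidity} gives the following.

\begin{corollary}\label{flux}
If the equation is not linear, then for every $p$ there is $g\in C^\infty(\TT)$ with $\cD(p,g)\ne0$.
\end{corollary}

\begin{lemma}\label{first}
As $\ve\downarrow0$, $\ve^{-1}\log\Theta(p,\ve g)\to N(p,g)$ in $C(\TT)$, uniformly for $(p,g)$ in compact subsets of $\RR^{n-1}\times C^2(\TT)$.
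\end{lemma}

\begin{proof}
Let $\ve_k\downarrow0$ and $(p_k,g_k)\to(p,g)$. By \eqref{hom}, the functions
\[
w_k=\ve_k^{-1}\big(U_{p_k,\ve_kg_k}-y_n+p_k\cdot y'\big)
\]
solve $F=0$. They are bounded by $\|g_k\|_\infty$ and equal $-g_k$ on the boundary. By (F3) and uniqueness they converge to $w$, together with their gradients, up to the boundary. It remains to note that $\Theta(p_k,\ve_kg_k)=1+\ve_k\pa_nw_k$.
\end{proof}

\begin{lemma}\label{twoscale}
Let $\phi\in C^\infty(\TT)$, $g\in C^\infty(\TT\times\TT)$, and $\phi_m(x')=\phi(x')+m^{-1}g(x',mx')$ for $m\in\mathbb N$. Then, uniformly in $x'$ as $m\to\infty$,
\[
\log s_{\phi_m}(x')-\log s_\phi(x')-\log\Theta\big(\nabla\phi(x'),g(x',\cdot)\big)(mx')\to0.
\]
\end{lemma}

\begin{proof}
Take any sequence $x_m'$ and write $x_m'=z_m'+y_m'/m$ with $mz_m'\in\ZZ^{n-1}$ and $y_m'\in[0,1]^{n-1}$. Passing to a subsequence, assume $x_m'\to\bar x'$ in $\TT$ and $y_m'\to\bar y'$. Put $p=\nabla\phi(\bar x')$, $z_m=(z_m',\phi(z_m'))$ and
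\[
v_m(y)=m\,u_{\phi_m}(z_m+y/m).
\]
The function $v_m$ solves $F=0$ above a graph which converges in $C^2_{\rm loc}$ to $p\cdot y'+g(\bar x',y')$.

By (F3), $u_\phi$ is Lipschitz and $C^1$ up to the boundary. Hence \eqref{sandwich} shows that $v_m-m\,u_\phi(z_m+y/m)$ is uniformly bounded, and
\[
m\,u_\phi(z_m+y/m)\to s_\phi(\bar x')\,(y_n-p\cdot y')^+.
\]
By (F3), \eqref{hom} and uniqueness, $v_m\to s_\phi(\bar x')U_{p,g(\bar x',\cdot)}$, with convergence of gradients up to the boundary. So
\[
s_{\phi_m}(x_m')\to s_\phi(\bar x')\,\Theta(p,g(\bar x',\cdot))(\bar y').
\]
The lemma follows from the continuity and positivity of $\Theta$.
\end{proof}

\subsection{Perturbation of the boundary}

\begin{lemma}\label{density}
Suppose the equation is not linear. Given $\phi_0\in C^\infty(\TT)$, $\eta>0$ and $j\in\mathbb N$, there is $\phi\in C^\infty(\TT)$ with
\[
\|\phi-\phi_0\|_{C^1}\le3\eta,\qquad \big|\{|\log s_\phi|>j\}\big|>1-1/j.
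\]
\end{lemma}

\begin{proof}
By Corollary \ref{flux} and continuity, $\TT$ is covered by finitely many open sets, on each of which $\cD(\nabla\phi_0(x'),g_i)\neq0$ for a single smooth $g_i$. Multiply the $g_i$ by nonnegative cutoffs in $x'$ with disjoint supports and add. This gives $g\in C^\infty(\TT\times\TT)$ such that
\[
D(x')=\cD\big(\nabla\phi_0(x'),g(x',\cdot)\big)
\]
is nonzero outside a set of measure less than $1/(4j)$. Fix $T>0$ so that $|\log s_{\phi_0}+TD|>j+1$ outside a set of measure less than $1/(2j)$. By Chebyshev's inequality it suffices to arrange
\begin{equation}\label{goal}
\|\log s_\phi-\log s_{\phi_0}-TD\|_{L^1}<\frac1{2j}.
\end{equation}
Decreasing $\eta$, we may assume that
\begin{equation}\label{cont}
\big|\cD(\nabla\phi_0(x')+q,g(x',\cdot))-D(x')\big|\le\frac1{4jT}\qquad\text{for }|q|\le\eta.
\end{equation}

Choose $\chi\in C_c^\infty(B'_\eta(0))$ with $0\le\chi\le1$ and $\chi=1$ on $B'_{\eta/2}(0)$. Let $K$ be a large integer and $\ve=T/K$. Below, $C$ is independent of $K$. For $0\le k<K$ define
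\[
q_k=\nabla\phi_k-\nabla\phi_0,\qquad\chi_k=\chi(q_k),\qquad
\phi_{k+1}=\phi_k+\frac{\ve}{m_k}\,\chi_k(x')\,g(x',m_kx'),
\]
where the integer $m_k$ is taken large once $\phi_k$ is known. We shall use that $\xi(x',m x')\rightharpoonup0$ in $L^2$ as $m\to\infty$, whenever $\xi$ is continuous with mean zero in the second variable.

\smallskip\noindent\textbf{Bound for the slope.}
As $m_k\to\infty$ we have $q_{k+1}=q_k+\ve\chi_k\nabla_yg(x',m_kx')+o(1)$ uniformly. Moreover $q_{k+1}=q_k$ where $|q_k|\ge\eta$. For large $K$ and $m_k$ it follows that $|q_k|\le2\eta$ for all $k$, and that $\|q_{k+1}\|_2^2\le\|q_k\|_2^2+C\ve^2$. Therefore $\|\phi_K-\phi_0\|_{C^1}\le3\eta$ and
\begin{equation}\label{stop}
|\{\chi_k\ne1\}|\le CK\ve^2\le C/K.
\end{equation}

\smallskip\noindent\textbf{Bound for the normal derivative.}
Write
\[
N(\nabla\phi_k(x'),g(x',\cdot))(y')=D_k(x')+\xi_k(x',y'),
\]
where $\xi_k$ has mean zero in $y'$. The pairs $(\nabla\phi_k(x'),\chi_k(x')g(x',\cdot))$ stay in a compact set independent of $K$. By Lemmas \ref{first} and \ref{twoscale}, for large $m_k$,
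\[
\big|\log s_{\phi_{k+1}}-\log s_{\phi_k}-\ve\chi_kD_k-\ve\chi_k\xi_k(x',m_kx')\big|\le\ve\,\omega_K,
\]
where $\omega_K\to0$ as $K\to\infty$.

Let $M_k=\ve\sum_{i<k}\chi_i\xi_i(x',m_ix')$. For large $m_k$ we also have $\|M_{k+1}\|_2^2\le\|M_k\|_2^2+C\ve^2$, so $\|M_K\|_2\le CK^{-1/2}$. By \eqref{cont} and \eqref{stop}, $\|\chi_kD_k-D\|_{L^1}\le1/(4jT)+C/K$. Summing over $k$,
\[
\|\log s_{\phi_K}-\log s_{\phi_0}-TD\|_{L^1}\le\frac1{4j}+T\omega_K+CK^{-1/2}.
\]
This gives \eqref{goal} with $\phi=\phi_K$ when $K$ is large.
\end{proof}

\subsection{A barrier}

\begin{lemma}\label{barrier}
Suppose $n=2$ or $\Lambda/\lambda\le1+c_n$. Then there are $a\in(n-2,n-1)$, $\eta_0>0$, and a positive smooth function $G$ on $\{x\ne0:x_n\ge-\eta_0|x|\}$, homogeneous of degree $-a$, such that $\pp^+(D^2G)\le-c|x|^{-a-2}$.
\end{lemma}

\begin{proof}
By continuity it suffices to obtain $G>0$ and $\pp^+(D^2G)<0$ on the closed upper half of the unit sphere.

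If $n=2$, use polar coordinates and let $f(\theta)=e^{2K\pi}-e^{K\theta}$ with $K=2\Lambda/\lambda$. On the unit circle, $\pp^+(D^2f)\le\lambda f''+\Lambda|f'|<0$. So $G=|x|^{-a}f(\theta)$ works for small $a>0$.

If $n\ge3$, take $a=n-3/2$. Then $a(a+2-n)$ is less than $n-1$, the first Dirichlet eigenvalue of the hemisphere. So there is a smooth positive $f$ on the closed hemisphere with $\Delta_{S^{n-1}}f+a(a+2-n)f=-1$ and $f=1$ on the equator. The function $G=|x|^{-a}f(x/|x|)$ satisfies $\Delta G=-|x|^{-a-2}$. Now use $\pp^+(M)=\lambda\tr M+(\Lambda-\lambda)\tr M^+$.
\end{proof}

\section{Proof of the Main Theorems}\label{proofs}

\subsection{Proof of Theorem \ref{main1}}
Part (i) is Theorem \ref{dahlberg} after a linear change of variables.

For (ii), let $\mathcal U_j$ be the set of $\phi\in C^1(\TT)$ for which there is $t\in(0,1/j)$ such that
\[
E_j=\Big\{x'\in\TT:\Big|\log\frac{u_\phi(x';t)}{t}\Big|>j\Big\}
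\]
has measure greater than $1-1/j$. By \eqref{sandwich}, $\mathcal U_j$ is open. For smooth $\phi$ we have $u_\phi(x';t)/t\to s_\phi(x')$ uniformly, so $\mathcal U_j$ is dense by Lemma \ref{density}. By Baire's theorem, $\bigcap_j\mathcal U_j$ is a dense $G_\delta$.

If $\phi$ lies in this intersection, then $|E_j|\to1$. So almost every $x'$ belongs to infinitely many $E_j$, and such a point is not in $\cN(F,\phi)$. \qed

\subsection{Proof of Theorem \ref{main2}(i)}
We use a sawtooth region, as in the local Fatou theorems of Calder\'on and Stein (see \cite[Chapter VII]{St}).

If $F$ is convex, the closed convex cone $\{F\le0\}$ contains no line. Indeed, $F(\pm M)\le0$ forces $F(\pm M)=0$ by convexity. If $F$ is concave, the same holds for $\{F\ge0\}$. In either case there is a constant matrix $A$ with
\begin{equation}\label{pointed}
\tr(AM)\ge|M|\qquad\text{for all }M\in\Sigma.
\end{equation}

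The statement is local, so fix a positive solution $u$ in $D_4(0)$ vanishing on the graph. It is $C^2$ by (F1). The part of $\cN(F,\phi)$ in $\overline{B_1'(0)}$ is the union over $K\in\mathbb N$ of the compact sets
\[
E=\{x'\in\overline{B_1'(0)}:K^{-1}t\le u(x';t)\le Kt\text{ for }0<t\le1\}.
\]
Fix a nonempty one and put $e(y')=\dist(y',E)$. Constants may now depend on $K$. By Harnack's inequality and the interior gradient estimate,
\begin{equation}\label{saw}
c\,d\le u\le Cd,\qquad|\nabla u|\le C\qquad\text{in }\{e\le2d,\ 0<d\le1/2\}.
\end{equation}

Let $0\le\zeta\le1$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\chi_\ve=\zeta(e/d)\,\zeta(4d)\,\big(1-\zeta(d/\ve)\big).
\]
On each vertical line, $\nabla\chi_\ve$ is supported in three intervals of the form $s\le d\le2s$, and there $|\nabla\chi_\ve|\le C/d$. So $\int|\nabla\chi_\ve|\le C$. By \eqref{pointed} and \eqref{saw},
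\[
\int\chi_\ve|D^2u|\le\int\chi_\ve\tr(AD^2u)=-\int A\nabla u\cdot\nabla\chi_\ve\le C.
\]
Letting $\ve\to0$, we obtain
\begin{equation}\label{L1}
\int_{\{e<d<1/4\}}|D^2u|\,dx<\infty.
\end{equation}

For $x'\in E$ and $r<1/8$ define
\[
\gamma(x',r)=r^{-n}\int_{B_r'(x')}\Big(e(y')+\int_{e(y')}^{2r}t\,|D^2u|(y';t)\,dt\Big)dy'.
\]
We claim that $\beta(x',r)\le C\gamma(x',r)$. The set $W=\{y'\in B'_r(x'),\ r<d<2r\}$ is a bi-Lipschitz image of a cylinder. So Poincar\'e's inequality gives an affine function $\ell$ on $\RR^n$ with $|\nabla\ell|\le C$ and
\begin{equation}\label{poinc}
\fint_W\big(|u-\ell|+r|\nabla(u-\ell)|\big)\le Cr^2\fint_W|D^2u|\le Cr\gamma.
\end{equation}
On the vertical line over $y'$, apply Taylor's formula to $u-\ell$ from a height $s\in(r,2r)$ down to the height $e(y')$. At that height $u\le Ce(y')$. Averaging in $s$ and $y'$ and using \eqref{poinc}, we get
\begin{equation}\label{trace}
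\fint_{B_r'(x')}|\ell(y',\phi(y'))|\,dy'\le Cr\gamma.
\end{equation}
On the other hand $u\ge cr$ in $W$, and
\[
\fint_W\ell=\fint_{B_r'(x')}\ell(y',\phi(y'))\,dy'+\tfrac32r\,\pa_n\ell.
\]
If $\gamma$ is small, \eqref{poinc} and \eqref{trace} therefore force $\pa_n\ell\ge c$. Dividing \eqref{trace} by $r\pa_n\ell$ proves the claim in this case. If $\gamma$ is not small, the claim follows from $\beta\le CL$.

Finally, $x'\in E$ and $y'\in B_r'(x')$ imply $r\ge e(y')$. So by Fubini's theorem and \eqref{L1},
\[
\int_E\int_0^{1/8}\gamma\,\frac{dr}r\,dx'\le C\int_{B_2'(0)}\Big(1+\int_{\{t:\,e(y')<t<1/4\}}|D^2u|(y';t)\,dt\Big)dy'<\infty.
\]
Hence almost every point of $E$ lies in $\cB(\phi)$. \qed

\subsection{Proof of Theorem \ref{main2}(ii)}
We compare solutions on consecutive dyadic scales, and show that the errors are summable at almost every point.

Let $\eta>0$ be small in terms of $n,\lambda,\Lambda,L$. By the theorems of Rademacher and Egorov, it suffices to treat a compact set $E\subset\cB(\phi)$ with the following two properties. First, $\int_0^1\beta(z',r)\,dr/r$ is bounded on $E$. Second, for some $\delta>0$,
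\begin{equation}\label{flat}
|\phi(y')-\phi(z')-\nabla\phi(z')\cdot(y'-z')|\le\eta|y'-z'|\qquad\text{for }z'\in E,\ |y'-z'|\le\delta.
\end{equation}

\smallskip\noindent\textbf{Step 1: an approximate solution.}
Let $\hat E$ be the graph over $E$. Take a Whitney decomposition of $\RR^n\setminus\hat E$ into cubes $I$ of side $l_I$, and a partition of unity $\zeta_I$ supported in $I^*=\frac98I$ (see \cite[Chapter VI]{St}). We work so close to $\hat E$ that only cubes with $l_I\ll\delta$ occur. Let $z_I\in\hat E$ be a point nearest to $I$. Fix a dimensional constant $C_0$ such that $B'_{C_0l_I}(z_I')$ contains the projections of all cubes adjacent to $I$. Let $\ell_I$ attain the infimum defining $\beta_I:=\beta(z_I',C_0l_I)$, and put
\[
\rho(x)=x_n-\sum_I\zeta_I(x)\ell_I(x'),\qquad\rho=0\text{ on }\hat E.
\]
For adjacent cubes, $|\ell_I-\ell_{I'}|\le C(\beta_I+\beta_{I'})l_I$ on the projection of $I^*$. This and \eqref{flat} give
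\begin{equation}\label{rho}
|D^2\rho(x)|\le C\sum_{I:\,x\in I^*}\frac{\beta_I}{l_I},\qquad|\rho-d|\le C\eta\,l_I\ \text{ on }I^*.
\end{equation}

Call $I$ \emph{near} if $2I$ meets the graph, and \emph{far} otherwise. Set $b_I=\beta_I+1$ for near cubes and $b_I=\beta_I$ for far cubes. Then
\begin{equation}\label{pack}
\sum_Ib_Il_I^{n-1}<\infty.
\end{equation}
Indeed, for near cubes the dilates $\frac52I$ have bounded overlap, and each contains a piece of the graph of measure at least $cl_I^{n-1}$. For the terms $\beta_I$, fix $y'$ and let $z'\in E$ be nearest to it. Boundedly many cubes of each size have a projection containing $y'$, and for these $\beta_I\le C\beta(z',Cl_I)$. So the sum of these $\beta_I$ is bounded uniformly in $y'$, and we integrate in $y'$.

Let $\tilde\rho=\rho\sum_{I\text{ far}}\zeta_I$, with $\tilde\rho=0$ on $\hat E$. This function is continuous and vanishes on the graph. For a far cube we have $d\ge cl_I$ on $I^*\cap\Omega_\phi$. So by \eqref{rho}, for small $\eta$,
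\begin{equation}\label{rhot}
\tilde\rho\ge0\ \text{ in }\Omega_\phi,\qquad|\tilde\rho-\rho|\le C\sum_{I\text{ near}}l_I\,1_{I^*}.
\end{equation}

\smallskip\noindent\textbf{Step 2: comparison at one scale.}
Let $G$ and $a$ be as in Lemma \ref{barrier}. Let $R_I$ be a rotation taking the inner unit normal at $z_I$ to $e_n$, and put
\[
G_I(x)=l_I^a\,G\big(R_I(x-z_I+l_Ie_n)\big).
\]
For $x\in\overline{\Omega_\phi}$ we have $|x-z_I+l_Ie_n|\ge c(l_I+|x-z_I|)$. By \eqref{flat}, for small $\eta$ the function $G_I$ is defined on $\overline{\Omega_\phi}\cap B_\delta(z_I)$. On that set,
\begin{equation}\label{GI}
c\,1_{I^*}\le G_I\le C\Big(\frac{l_I}{l_I+|x-z_I|}\Big)^a,\qquad\pp^+(D^2G_I)\le-c\,l_I^{-2}1_{I^*}.
\end{equation}

Fix $x_0'\in E$. For large $k$ put $r_k=2^{-k}$ and $D^k=D_{r_k}(x_0')$, and let $u_k\ge0$ solve $F=0$ in $D^k$ with boundary data $\tilde\rho$. Let $\mathcal I_k$ be the family of cubes for which $I^*$ meets $\overline{D^k}$. Each of them has $l_I+|z_I'-x_0'|\le Cr_k$. Define
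\[
P_k=C_1\sum_{I\in\mathcal I_k}b_Il_IG_I,\qquad p_k=r_k+\sum_{I\in\mathcal I_k}b_I\Big(\frac{l_I}{r_k}\Big)^{1+a}.
\]
Since $1+a>n-1$, \eqref{pack} shows that the first series converges in $C^2_{\rm loc}(D^k)$. Its sum is lower semicontinuous on $\overline{D^k}$.

Take $C_1$ large. By \eqref{ell}, \eqref{rho}, \eqref{GI} and the subadditivity of $\pp^+$, the function $\rho+P_k$ is a supersolution and $\rho-P_k$ is a subsolution of $F=0$. By \eqref{rhot} they enclose $\tilde\rho$ on $\pa D^k$. Hence $|u_k-\rho|\le P_k$. Since $a<n$, \eqref{GI} gives
\begin{equation}\label{onescale}
\fint_{D^k}|u_k-\rho|\le Cr_kp_k.
\end{equation}

\smallskip\noindent\textbf{Step 3: summation over the scales.}
Because $a>n-2$, the Marcinkiewicz-type estimate
\[
\int_E\sum_k(p_k-r_k)\,dx_0'\le C\sum_Ib_I\,l_I^{1+a}\sum_{k:\,r_k\ge cl_I}r_k^{n-2-a}\le C\sum_Ib_Il_I^{n-1}<\infty
\]
holds. So $\sum_kp_k<\infty$ for almost every $x_0'\in E$, and we fix such a point.

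We have $u_k\le Cr_k$ by the maximum principle. By \eqref{rho} and \eqref{onescale}, $\fint_{D^k}|u_k-d|\le C(p_k+\eta)r_k$. For small $\eta$ and $k\ge k_0$, Harnack's inequality then gives
\begin{equation}\label{lower}
u_k,\ u_{k+1}\ge cr_k\qquad\text{in }D^{k+2}\cap\{d\ge\sigma r_{k+2}\},
\end{equation}
with $\sigma$ as in Lemma \ref{dss}.

Extended by zero below the graph, $|u_k-u_{k+1}|$ is a subsolution. By (F1) and \eqref{onescale},
\[
|u_k-u_{k+1}|\le r_k\tilde p_k\quad\text{in }D^{k+2},\qquad\tilde p_k:=C(p_k+p_{k+1}).
\]
By \eqref{lower}, for a large constant $K$ the function $\big((1+K\tilde p_k)u_{k+1}-u_k\big)/(r_k\tilde p_k)$ satisfies the hypotheses of Lemma \ref{dss} in $D^{k+2}$. The same holds with $u_k$ and $u_{k+1}$ exchanged. Therefore
\[
\Big|\log\frac{u_k(x_0';t)}{u_{k+1}(x_0';t)}\Big|\le K\tilde p_k\qquad\text{for }0<t<r_{k+2}.
\]
If $r_{k+3}\le t<r_{k+2}$, summing these inequalities shows that $u_{k_0}(x_0';t)$ is comparable to $u_k(x_0';t)$, with constants independent of $k$. The latter is comparable to $t$. Hence $x_0'\in\cN(F,\phi)$. \qed

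\subsection{Proof of Corollary \ref{limits}}
Let $F$ be convex. Then $F(M)\ge\tr(AM)$ for some matrix $\lambda I\le A\le\Lambda I$, so $u$ is a supersolution for $\mathcal L=\tr(AD^2)$. Let $h>0$ solve $\mathcal Lh=0$ in $\Omega_\phi$ near $x'$ and vanish on the graph. We show that $u(x';t)/h(x';t)$ has a limit in $(0,\infty]$ at every $x'$. This is a simple case of Na\"im's theorem on fine limits \cite{Na}.

The quantity $m(r)=\inf_{D_r(x')}u/h$ is positive for small $r$, by Corollary \ref{bhp} applied to an $\mathcal L$-harmonic minorant of $u$. It increases to some $m\in(0,\infty]$ as $r\downarrow0$. If $m=\infty$ we are done.

Otherwise suppose that $u(x';r)\ge(m+\ve)h(x';r)$ for arbitrarily small $r$. Then $w=u-m(8r)h$ is a nonnegative $\mathcal L$-supersolution in $D_{8r}(x')$. By Harnack's inequality and the interior gradient estimate, $|\nabla\log(u/h)|\le C/r$ near $(x',\phi(x')+r)$. So $w\ge\frac\ve2h$ on a ball of radius $cr$ about that point, where $c$ depends on $\ve$ and $m$ but not on $r$. The weak Harnack inequality gives $w\ge c\,h(x';r)$ on the top face of $D_{4r}(x')$. Apply Corollary \ref{bhp} to the $\mathcal L$-harmonic minorant of $w$ in $D_{4r}(x')$ whose data is a bump of that height on the top face. This yields $w\ge ch$ in $D_r(x')$. Hence $m(r)\ge m(8r)+c$, which is impossible for small $r$. So the limit equals $m$.

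If $F$ is concave, then $u$ is a subsolution for some such $\mathcal L$. The same argument, with $\bar m(r)=\sup_{D_r(x')}u/h<\infty$ and $w=\bar m(8r)h-u$, gives a limit in $[0,\infty)$.

By Theorem \ref{dahlberg}, $h(x';t)/t$ has a finite positive limit for almost every $x'$. This proves the assertions about $u(x';t)/t$. If that quotient tends to zero, Harnack's inequality and the interior gradient estimate show that $\nabla u\to0$ in every nontangential cone. \qed

\begin{thebibliography}{99}
\bibitem{AN} D. E. Apushkinskaya and A. I. Nazarov, \emph{A counterexample to the Hopf--Oleinik lemma (elliptic case)}, Anal. PDE \textbf{9} (2016).
\bibitem{Caf} L. A. Caffarelli, \emph{Interior a priori estimates for solutions of fully nonlinear equations}, Ann. of Math. \textbf{130} (1989).
\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, AMS Colloquium Publications 43, 1995.
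\bibitem{Dah} B. E. J. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. \textbf{65} (1977).
\bibitem{DS} D. De Silva and O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations \textbf{269} (2020).
\bibitem{Dor} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. \textbf{95} (1985).
\bibitem{FGMS} E. Fabes, N. Garofalo, S. Mar\'in-Malave and S. Salsa, \emph{Fatou theorems for some nonlinear elliptic equations}, Rev. Mat. Iberoamericana \textbf{4} (1988).
\bibitem{JK} D. Jerison and C. E. Kenig, \emph{Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. \textbf{46} (1982).
\bibitem{LN1} J. L. Lewis and K. Nystr\"om, \emph{Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007).
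\bibitem{LN2} J. L. Lewis and K. Nystr\"om, \emph{Regularity and free boundary regularity for the $p$ Laplacian in Lipschitz and $C^1$ domains}, Ann. Acad. Sci. Fenn. Math. \textbf{33} (2008).
\bibitem{LZ} Y. Lian and K. Zhang, \emph{Boundary Lipschitz regularity and the Hopf lemma for fully nonlinear elliptic equations}, Potential Anal. (2024).
\bibitem{MW} F. Ma and L. Wang, \emph{Boundary first order derivative estimates for fully nonlinear elliptic equations}, J. Differential Equations \textbf{252} (2012).
\bibitem{MMS} L. Modica, S. Mortola and S. Salsa, \emph{A nonvariational second order elliptic operator with singular elliptic measure}, Proc. Amer. Math. Soc. \textbf{84} (1982).
\bibitem{Na} L. Na\"im, \emph{Sur le r\^ole de la fronti\`ere de R. S. Martin dans la th\'eorie du potentiel}, Ann. Inst. Fourier \textbf{7} (1957).
\bibitem{Saf} M. V. Safonov, \emph{Boundary estimates for positive solutions to second order elliptic equations}, arXiv:0810.0522.
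\bibitem{SS} L. Silvestre and B. Sirakov, \emph{Boundary regularity for viscosity solutions of fully nonlinear elliptic equations}, Comm. Partial Differential Equations \textbf{39} (2014).
\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\bibitem{Tol} X. Tolsa, \emph{Unique continuation at the boundary for harmonic functions in $C^1$ domains and Lipschitz domains with small constant}, Comm. Pure Appl. Math. \textbf{76} (2023).
\bibitem{W1} T. H. Wolff, \emph{Gap series constructions for the $p$-Laplacian}, J. Anal. Math. \textbf{102} (2007).
\bibitem{W2} T. H. Wolff, \emph{Counterexamples with harmonic gradients in $\RR^3$}, in Essays on Fourier analysis in honor of Elias M. Stein, Princeton University Press, 1995.
\end{thebibliography}

\end{document}
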